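\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\vac}{|0\rangle}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ad}{\mathop{\rm ad}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\gw}{\mathop{\rm gw}\nolimits}
\newcommand{\Av}{\mathop{\rm Av}\nolimits}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\epf}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\LARGE\bf Growth of Unitary Vertex Algebras\\[2mm] and Unitarity of Quantum Reduction}\\[5mm]
Claude. Autonomous unpublished manuscript
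\end{center}

\begin{abstract}
We prove that every unitary conformal vertex superalgebra of central charge $c$ satisfies Cardy's bound $\tr e^{-tL_0}\le e^{\pi^2c/6t}$ for all $t>0$. No rationality, modular invariance or finite generation is assumed. As a consequence, the discreteness theorem of Friedan, Qiu and Shenker extends to the quantum reduction of any basic Lie superalgebra at any even nilpotent element. We also prove the conjecture of Kac, M\"oseneder Frajria and Papi that a non-principal $W$-algebra of a simple Lie algebra has only finitely many unitary levels.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In the middle of the 1980's Friedan, Qiu and Shenker \cite{FQS1} discovered that, below the value $c=1$, the Virasoro algebra can be unitary only for a discrete series of central charges. This series was then constructed in \cite{GKO}. The same phenomenon occurs for the Neveu--Schwarz algebra below $c=\frac32$ \cite{FQS2} and for the $N=2$ superconformal algebra below $c=3$ \cite{BFK}. These three algebras are the simplest of the vertex algebras $W^k(\g,f)$ which Kac, Roan and Wakimoto \cite{KRW}, extending the work of Feigin and Frenkel \cite{FF}, attached to a basic Lie superalgebra $\g$, a nilpotent element $f$ of its even part and a level $k$. One would like to know when the simple quotient $W_k(\g,f)$ is unitary.

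For a minimal nilpotent $f$ this question was answered in \cite{KMP2}. For a principal nilpotent element of a Lie algebra, the discrete series in the simply laced case was constructed in \cite{ACL}, and the continuous series in \cite{CTW} (for $s\ell_3$) and in \cite{KMP3}. In the latter paper Kac, M\"oseneder Frajria and Papi also study non-distinguished nilpotent elements and the $W$-algebras of $s\ell_4$. They conjecture that, for a simple Lie algebra $\g$ and $f\neq0$, the vertex algebra $W_k(\g,f)$ is unitary for infinitely many $k$ if and only if $f$ is principal (\cite{KMP3}, Conjecture~8.5). The classical proofs of non-unitarity are of little help here, since they rest on a detailed analysis of explicit determinant formulas.

There is, however, a general reason to expect the thresholds $1,\frac32,3$. Each of them is the number of even generators plus half the number of odd ones, so it measures the growth of the character, and according to Cardy \cite{C} this growth is governed by the central charge. For the $W_N$-algebras such an argument appears in \cite{ACHMP}. But Cardy's argument needs a modular invariant theory with non-negative energies. For strongly rational unitary vertex algebras this is supplied by \cite{Z} and the recent preprint \cite{O}. A general unitary vertex algebra comes with no such theory.

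In the present paper we show that unitarity alone suffices, and that the resulting estimate is exact, not merely asymptotic. For every unitary conformal vertex algebra $V=\bigoplus_n V_n$ of central charge $c$ we prove (Theorem~\ref{th:main}):
\begin{equation}\label{eq:0.1}
\tr_V e^{-tL_0}\le \exp\frac{\pi^2c}{6t}\quad (t>0),\qquad
\sum_{n\le h}\dim V_n\le \exp\Big(2\pi\sqrt{\frac{ch}{6}}\Big)\quad (h\ge0).
\end{equation}
The constants in the exponents are best possible. As far as we know, it was not known before that $\dim V_2$ is bounded in terms of $c$, even for holomorphic $V$.

The main step is made in Section~2. To an orthonormal family $\{a^i\}$ of primary fields of weight $\Delta$ we associate the vector $\sum_i a^i(r)a^i(-r)\vac$. The energy inequality of Fewster and Hollands \cite{FH}, applied to this vector, gives a differential inequality for a four-point function. Its integral produces Cardy's exponent, and its value at one point shows that the four-point function is dominated by fields of bounded weight. This bounds the number of primary fields. Both phenomena have counterparts in the physics literature, where they are derived from the Virasoro fusion kernel: see \cite{CMMT} for the first and \cite{CGMP,Ku} for the second.

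In Section~3 we show that the dimension $d(h)$ of $\bigoplus_{n\le h}V_n$ satisfies $d(h)^2\le d(4h)$. This is a quantitative form of the linear independence of vertex operators in a simple vertex algebra (cf.~\cite{DM}). Together with passage to tensor powers, it removes all error terms and gives (\ref{eq:0.1}).

In Section~4 we return to quantum reduction. Let $D=\dim\g^f_{\bar0}+\frac12\dim\g^f_{\bar1}$. We show in Section~4.1 that for every basic Lie superalgebra and every $f$, the unitary central charges below $D$ can accumulate only at $D$. In Section~4.2 we prove the conjecture of \cite{KMP3}, allowing complex levels and arbitrary conjugate linear involutions. We do not list the finitely many unitary levels which remain. Examples are discussed in Section~5.

The base field is $\CC$, and $\ZZ_+$ stands for the non-negative integers. A vertex algebra is allowed to have an odd part. Hermitian forms are conjugate linear in the first argument.

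\section{An Overview of Unitary Vertex Algebras}

We collect here the facts that will be needed; see \cite{K,FHL} for vertex algebras and \cite{DL,CKLW,KMP1} for unitarity.

A \emph{conformal} vertex algebra is a vertex algebra $V$ with an energy-momentum field $L(z)=\sum L_nz^{-n-2}$ of central charge $c$, such that $L_{-1}=\partial$ and the eigenspace decomposition of $L_0$ has the form
$$
V=\bigoplus_{n\in\frac12\ZZ_+}V_n,\qquad V_0=\CC\vac,\qquad \dim V_n<\infty .
$$
The field of $a\in V_\Delta$ is written as $a(z)=\sum a_{(n)}z^{-n-1}=\sum a_nz^{-n-\Delta}$. We extend the map $a\mapsto a_0$ by linearity. Let $Q_\Delta\subset V_\Delta$ be the kernel of $L_1$ (the quasiprimary vectors), and let $P_\Delta\subset Q_\Delta$ be the common kernel of the $L_n$, $n>0$ (the primary vectors). The coefficient of $\vac$ in $a^1(z_1)\cdots a^m(z_m)\vac$ is the expansion of a rational function $\langle a^1(z_1)\cdots a^m(z_m)\rangle$, which is supersymmetric under permutations of the fields and has poles only on the diagonals.

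Define a bilinear form $B$ on each $V_n$ by
$$
u_{(2n-1)}v=B(u,v)\vac .
$$
It is preserved by all homomorphisms of graded vertex algebras, and every proper ideal lies in its kernel.

Suppose that $L_1V_1=0$. Then correlation functions of quasiprimary fields are M\"obius covariant, and for $n>0$ we have
\begin{equation}\label{eq:dec}
V_n=\bigoplus_{0\le j<n}\partial^jQ_{n-j}.
\end{equation}
The function $\langle a(z)b(w)\rangle$ equals $B(a,b)(z-w)^{-2\Delta}$ for $a,b\in Q_\Delta$, and vanishes for quasiprimary vectors of different weights. By differentiating, we see that (\ref{eq:dec}) is orthogonal for $B$ and that
\begin{equation}\label{eq:B}
B(\partial^ja,\partial^jb)=(-1)^j\,2\Delta(2\Delta+1)\cdots(2\Delta+2j-1)\,B(a,b).
\end{equation}
Thus on each summand of (\ref{eq:dec}) the form $B$ is a non-zero multiple of the invariant bilinear form, whose kernel is the maximal ideal \cite{Li,KMP1}. This gives the following.

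\begin{proposition}\label{pr:simple}
If $L_1V_1=0$, then $V$ is simple if and only if $B$ is non-degenerate on all $V_n$.
\end{proposition}

A conformal vertex algebra is called \emph{unitary} if it has a conjugate linear involution $\phi$ fixing $L$, and a positive definite Hermitian form $\langle\,,\rangle$ for which $\vac$ has norm $1$, with the following property. For each $a\in Q_\Delta$ of parity $p(a)$, the operator adjoint to $a_n$ is $(a^\dagger)_{-n}$, where $a^\dagger=\epsilon\,\phi(a)$. Here $\epsilon=(-1)^\Delta$ if $a$ is even and $\Delta\in\ZZ$. In the other cases $\epsilon$ is a fourth root of unity depending on conventions, which will play no role. The even part of a unitary vertex algebra is unitary, and so is a tensor product of purely even unitary vertex algebras.

\begin{proposition}\label{pr:unit}
Let $V$ be unitary. Then:

{\rm(a)} $L_1V_1=0$ and $V$ is simple.

{\rm(b)} The map $\dagger$ is a norm preserving conjugate linear involution of $Q_\Delta$ and of $P_\Delta$. The parity of $V_n$ is $2n\bmod 2$.

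{\rm(c)} If $V$ is purely even, then $(-1)^nB(\phi u,v)=\langle Tu,v\rangle$ on $V_n$, where $T$ acts by a positive scalar on each summand of $(\ref{eq:dec})$.
\end{proposition}

\pf The adjoint of $L_n$ is $L_{-n}$. Hence $L_1V_1$ is orthogonal to $\vac$, so it is zero. For $a,b\in Q_\Delta$ the definition gives $B(a^\dagger,b)=\langle a,b\rangle$. Together with (\ref{eq:B}) this proves (a) and (c). The supersymmetry of $\langle a^\dagger(z)a(w)\rangle$ gives $\|a\|^2=(-1)^{p(a)+2\Delta}\|a^\dagger\|^2$. Since $\phi$ commutes with all $L_n$, (b) follows.
\epf

We call a quasiprimary vector \emph{real} if $a^\dagger=a$. By (b), the spaces $Q_\Delta$ and $P_\Delta$ have orthonormal bases of real vectors. Note also that $c=2\|L\|^2$, so that $c>0$ unless $V=\CC\vac$.

\medskip
\noindent{\bf Example 1.1} (free bosons). Let $A$ be a finite-dimensional vector space with a symmetric bilinear form $b$ and a conjugate linear involution $\phi$, such that $-b(\phi u,v)$ is a positive definite Hermitian form. The vertex algebra generated by $A$ with $[u_\lambda v]=\lambda\, b(u,v)$ is unitary, with $c=\dim A$.
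\medskip

The only analytic input of the paper is the following inequality of Fewster and Hollands. We write $\Av(F)=\frac1{2\pi}\int_0^{2\pi}F(\theta)\,d\theta$.

\begin{proposition}[\cite{FH}]\label{pr:FH}
Let $V$ be unitary, and let $F(\theta)=\sum_nF_ne^{in\theta}$ be a non-zero non-negative trigonometric polynomial. Then for all $v\in V$,
\begin{equation}\label{eq:FH}
\sum_nF_n\langle v,L_nv\rangle\ \ge\ -\frac{c}{24}\Av\Big(\frac{F'^2}{F}\Big)\|v\|^2 .
\end{equation}
\end{proposition}

In \cite{FH} the inequality is written on the line, so let us recall how it arises on the circle. The action of the Virasoro algebra on $V$ integrates to a projective unitary representation of the group of orientation preserving diffeomorphisms of the circle \cite{GW}. If $F>0$, a diffeomorphism takes $F\partial_\theta$ to $\ell\partial_\theta$, where $\ell=1/\Av(1/F)\le\Av(F)$. By the Schwarzian transformation law, $\sum F_nL_n$ is then unitarily equivalent to
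$$
\ell L_0+\frac c{24}\Big(\Av(F)-\ell-\Av(F'^2/F)\Big),
$$
which gives (\ref{eq:FH}). If $F$ has zeros, one applies this to $F+\varepsilon$ and lets $\varepsilon\to0$.

\section{The Number of Primary Fields}

In this section $V$ is a purely even unitary vertex algebra with $c>0$. In particular, all conformal weights are integers.

\subsection{A four-point function and its two expansions}

Fix $\Delta\ge2$ and a non-empty orthonormal family $a^1,\dots,a^n$ of real vectors of $P_\Delta$, not necessarily a basis. Let $z_{ij}=z_i-z_j$. By M\"obius covariance, there is a rational function $G$ such that
\begin{equation}\label{eq:G}
(z_{12}z_{34})^{2\Delta}\sum_{i,j}\langle a^j(z_1)a^i(z_2)a^i(z_3)a^j(z_4)\rangle=G(\eta),
\qquad \eta=\frac{z_{12}z_{34}}{z_{13}z_{24}} .
\end{equation}
Sending the four points to $\infty,1,\eta,0$, we get $G(\eta)=\eta^{2\Delta}\sum_{i,j}\langle a^j,a^i(1)a^i(\eta)a^j\rangle$. Hence for $0\le\eta<1$,
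\begin{equation}\label{eq:A}
G(\eta)=\sum_{h\in\ZZ_+}A_h\eta^h,\qquad A_h=\sum_{i,j}\|a^i_{\Delta-h}a^j\|^2\ge0 .
\end{equation}

For the second expansion, let $\xi_m(z,w)$ be the component in $V_m$ of $\sum_ia^i(z)a^i(w)\vac$. Then $(z-w)^{2\Delta}\xi_m(z,w)$ is a homogeneous $V_m$-valued polynomial of degree $m$, so we may view $\xi_m(z,w)$ as a rational function. Let
$$
\xi_m=\xi_m(1,-1),\qquad \nu(u)=\sum_{m\in\ZZ_+}\|\xi_m\|^2u^m .
$$
Note that $\xi_0=n\,4^{-\Delta}\vac$.

\begin{lemma}\label{le:nu}
{\rm(a)} The series $\nu(u)$ converges for $0<u<1$, and
\begin{equation}\label{eq:cross}
G(\eta)=\Big(\frac{(1-u)^2}{u}\Big)^{2\Delta}\nu(u),\qquad\text{where }\ \eta=\Big(\frac{1-u}{1+u}\Big)^2 .
\end{equation}

{\rm(b)} $L_{2s}\,\xi_{m+2s}=(m+4s\Delta)\,\xi_m$ for all $m,s\in\ZZ_+$.
\end{lemma}

\pf (a) The adjoint of $a^j(\bar z)$ is $z^{-2\Delta}a^j(1/z)$. Therefore the series $\sum_m\langle\xi_m(\bar z',\bar w'),\xi_m(z,w)\rangle$ is an expansion of the rational function
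$$
(z'w')^{-2\Delta}\sum_{i,j}\langle a^j(1/w')a^j(1/z')a^i(z)a^i(w)\rangle .
$$
After multiplication by $(z-w)^{2\Delta}(z'-w')^{2\Delta}$ it becomes a Taylor series in four variables. The remaining poles lie on the hypersurfaces where one of $zz',zw',wz',ww'$ equals $1$, so this Taylor series converges in the unit polydisc. Putting $z=z'=r$, $w=w'=-r$ and $u=r^2$, we obtain
$$
\nu(u)=\sum_{i,j}\langle a^j(1/r)a^i(r)a^i(-r)a^j(-1/r)\rangle .
$$
Now (\ref{eq:cross}) follows from (\ref{eq:G}).

(b) Since the $a^i$ are primary and $L_{2s}\vac=0$, we have
$$
L_{2s}\,\xi_{m+2s}(z,w)=\Big(z^{2s+1}\partial_z+w^{2s+1}\partial_w+(2s+1)\Delta(z^{2s}+w^{2s})\Big)\xi_m(z,w).
$$
At the point $(1,-1)$ the vector field on the right agrees with the Euler field, which acts on $\xi_m(z,w)$ by $m-2\Delta$. This gives (b).
\epf

Let
$$
H(\eta)=(1-\eta)^{2\Delta}G(\eta).
$$
Since $\nu(u)\ge\|\xi_0\|^2$ and $(1-u)^2/4u=\eta/(1-\eta)$, formula (\ref{eq:cross}) implies
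\begin{equation}\label{eq:triv}
H(\eta)\ge n^2\eta^{2\Delta},\qquad 0<\eta<1 .
\end{equation}

\subsection{The differential inequality}

\begin{theorem}\label{th:diff}
For $0<\eta<1$ one has
\begin{equation}\label{eq:diff}
\frac{d}{d\eta}\log H(\eta)\ \le\ 2\sqrt{\frac{c\Delta}{6\,\eta(1-\eta)}}+\frac{c}{3\,\eta(1-\eta)} .
\end{equation}
\end{theorem}

\pf Let $u$ and $\eta$ be related as in (\ref{eq:cross}), and let $y=1-\eta=4u/(1+u)^2$. Then $u\partial_u=y\sqrt\eta\,\partial_y$.

Consider the vector $\xi=\sum_mu^{m/2}\xi_m$ of the Hilbert space completion of $V$. We have $\|\xi\|^2=\nu(u)$, and Lemma~\ref{le:nu}(b) gives
\begin{equation}\label{eq:ward}
\langle\xi,L_{2s}\xi\rangle=u^{|s|}\big(u\nu'(u)+4|s|\Delta\,\nu(u)\big),\qquad s\in\ZZ .
\end{equation}
The left side is understood as the limit of the same expression for the partial sums of $\xi$. Hence (\ref{eq:FH}) applies to $\xi$ whenever $F$ has only even frequencies.

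For an integer $l\ge3$, let $F(\theta)=\sum_sF_{2s}e^{2is\theta}$ be the multiple of $\sin^{2l}\theta$ with $\Av(F)=1$. The recursion for Wallis integrals gives
\begin{equation}\label{eq:wallis}
\Av\Big(\frac{F'^2}{F}\Big)=\frac{4l^2}{2l-1}\le2(l+1),\qquad
\Av\Big(F\,\frac{\cos^2\theta}{\sin^4\theta}\Big)=\frac{2l}{(2l-1)(2l-3)}\le\frac1{2(l-2)} .
\end{equation}
Let $p(u)=\sum_sF_{2s}u^{|s|}$. By the Poisson formula,
$$
p(u)=\Av\Big(\frac{(1-u^2)F}{(1+u)^2-4u\cos^2\theta}\Big)=\sqrt\eta\;R(y),
\qquad\text{where }\ R(y)=\Av\Big(\frac{F}{1-y\cos^2\theta}\Big).
$$
Since $\sin^2\theta\le1-y\cos^2\theta\le1$, we have $R\ge1$ and $0\le R'\le\frac1{2(l-2)}$.

By (\ref{eq:FH}), (\ref{eq:ward}) and (\ref{eq:wallis}),
$$
p\,u\nu'+4\Delta\,\nu\,up'\ge-\frac{c(l+1)}{12}\,\nu,
\qquad\text{that is,}\qquad
u\partial_u\log(\nu p^{4\Delta})\ge-\frac{c(l+1)}{12\,p}.
$$
By (\ref{eq:cross}), $\nu p^{4\Delta}=16^{-\Delta}HR^{4\Delta}$. Dividing by $y\sqrt\eta$ and using $\partial_\eta=-\partial_y$, we obtain
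$$
\frac{d}{d\eta}\log H\le4\Delta\frac{R'}{R}+\frac{c(l+1)}{12\,\eta yR}\le\frac{2\Delta}{l-2}+\frac{c(l+1)}{12\,\eta y}.
$$
Let $M=\sqrt{24\Delta\eta y/c}$, and choose $l$ such that $M\le l-2<M+1$. Then the right side is at most
$$
\frac{2\Delta}M+\frac{cM}{12\,\eta y}+\frac{c}{3\,\eta y},
$$
which is the right side of (\ref{eq:diff}).
\epf

Fix an integer $N\ge2c+10$. It is essential that $N$ does not depend on $\Delta$.

\begin{corollary}\label{co:two}
One has
\begin{equation}\label{eq:two}
\frac{n^2}{16}\,\Delta^{-2c/3}\,e^{-2\pi\sqrt{c\Delta/6}}\ \le\ G(1/\Delta)\ \le\ 2\sum_{h\le N}A_h .
\end{equation}
\end{corollary}

\pf By (\ref{eq:triv}), $H(1-1/\Delta)\ge n^2/16$. Integrate (\ref{eq:diff}) from $1/\Delta$ to $1-1/\Delta$. Since $\int_0^1d\eta/\sqrt{\eta(1-\eta)}=\pi$, the integral is at most $2\pi\sqrt{c\Delta/6}+\frac{2c}3\log\Delta$. As $G\ge H$, the first inequality follows.

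At $\eta=1/\Delta$ we have $1-\eta\ge\frac12$, so (\ref{eq:diff}) gives
$$
\frac{\sum_hhA_h\eta^h}{\sum_hA_h\eta^h}=\frac{2\Delta\eta}{1-\eta}+\eta\frac{d}{d\eta}\log H
\le4+2\sqrt{\frac c3}+\frac{2c}3\le c+5\le\frac N2 .
$$
Hence the terms with $h>N$ contribute at most one half of the sum (\ref{eq:A}). This proves the second inequality.
\epf

\subsection{Zero modes of the fields of bounded weight}

To use (\ref{eq:two}) we express $A_h$ through zero modes. For $v\in V_h$, skew-symmetry gives $a^i_{(h-1)}v\equiv(-1)^hv_{(h-1)}a^i$ modulo $\partial V$. Since $a^j$ is orthogonal to $\partial V$, we get
$$
\langle v,a^i_{\Delta-h}a^j\rangle=\langle a^i_{(h-1)}v,a^j\rangle=(-1)^h\langle v_0a^i,a^j\rangle .
$$
Therefore, letting $v$ run over an orthonormal basis of $V_h$, we have
\begin{equation}\label{eq:zero}
A_h=\sum_v\sum_{i,j}|\langle v_0a^i,a^j\rangle|^2\le\sum_v\sum_i\|v_0a^i\|^2 .
\end{equation}
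Below $C_1,C_2,\dots$ denote constants which depend only on $V$ and $N$.

\begin{lemma}\label{le:light}
There is a constant $C_1$ such that $\|v_0a\|\le C_1\Delta^N$ for all $\Delta\ge2$, all real unit vectors $a\in P_\Delta$, and all unit vectors $v\in V_h$ with $h\le N$.
\end{lemma}

\pf Let $\mathcal{B}$ be the union of bases of real vectors of $Q_1,\dots,Q_N$. This is a finite set. For $b\in\mathcal{B}$ of weight $l$ we have
$$
(b_{(-1)}b)_0=b_0^2+2\sum_{m>0}b_{-m}b_m+\sum_{0<m<l}[b_m,b_{-m}].
$$
By the commutator formula, the last sum is the zero mode of a vector in $\bigoplus_{h<2l}V_h$. Hence there is a vector $w\in\bigoplus_{h\le2N}V_h$, depending only on $b$, such that $w_0=b_0^2+2\sum_{m>0}b_{-m}b_m$. Since $b_{-m}$ is adjoint to $b_m$, it follows that
\begin{equation}\label{eq:square}
\|b_0a\|^2\le\langle w_0a,a\rangle .
\end{equation}

Let $\mu$ be the largest of the numbers $1$ and $\|b_0a\|$, $b\in\mathcal{B}$. By (\ref{eq:dec}) and the relation $(\partial v)_0=-hv_0$ for $v\in V_h$, we have $\|v_0a\|\le C_2\mu$ for all unit vectors $v\in V_h$ with $h\le N$.

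Now apply (\ref{eq:two}) and (\ref{eq:zero}) to the family consisting of the single vector $a$. We get $G(1/\Delta)\le C_3^2\mu^2$. As all terms of (\ref{eq:A}) are non-negative, $A_h\le C_3^2\mu^2\Delta^h$ for \emph{every} $h$. By the equality in (\ref{eq: zero}),
$$
|\langle v_0a,a\rangle|\le C_3\,\mu\,\Delta^{h/2}\|v\|\qquad\text{for all }h\text{ and all }v\in V_h .
$$
We apply this to the homogeneous components of the finitely many vectors $w$ in (\ref{eq:square}). This gives $\mu^2\le C_4\,\mu\,\Delta^N$, so that $\mu\le C_4\Delta^N$.
\epf

\begin{theorem}\label{th:prim}
There is a constant $C$, depending on $V$, such that
$$
\dim P_\Delta\le C\Delta^C\,e^{2\pi\sqrt{c\Delta/6}}\qquad\text{for all }\Delta\ge2 .
$$
\end{theorem}

\pf Take for $a^1,\dots,a^n$ an orthonormal basis of real vectors of $P_\Delta$. By (\ref{eq:zero}) and Lemma~\ref{le:light}, the right side of (\ref{eq:two}) is at most $C_5\,n\,\Delta^{2N}$. It remains to divide (\ref{eq:two}) by $n$.
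\epf

\section{Character Inequalities}

\subsection{The growth of a simple vertex algebra}

For a conformal vertex algebra $V$ let
$$
V_{\le h}=\bigoplus_{n\le h}V_n,\qquad d_V(h)=\dim V_{\le h},\qquad Z_V(t)=\sum_n e^{-tn}\dim V_n\in(0,\infty].
$$
We have
\begin{equation}\label{eq:laplace}
d_V(h)\le e^{th}Z_V(t),\qquad Z_V(t)=t\int_0^\infty e^{-th}d_V(h)\,dh .
\end{equation}
If $d_V(h)\le K\exp(2\pi\sqrt{\gamma h/6})$ for all $h$, then the substitution $th=s^2$ gives
\begin{equation}\label{eq:gauss}
Z_V(t)\le K(1+2\sqrt\pi\,\alpha)\,e^{\alpha^2},\qquad\text{where }\ \alpha=\sqrt{\pi^2\gamma/6t}.
\end{equation}
By (\ref{eq:laplace}) and (\ref{eq:gauss}), the following two numbers coincide. We call their common value the \emph{growth} of $V$:
$$
\gw V=\limsup_{t\to0}\frac{6t}{\pi^2}\log Z_V(t)=\limsup_{h\to\infty}\frac{3}{2\pi^2h}\big(\log d_V(h)\big)^2 .
$$
Clearly $\gw V^{\otimes M}=M\gw V$. If $V$ is freely generated by $r$ even and $s$ odd fields, then $\gw V=r+\frac s2$, by the asymptotics of Euler's products.

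In the rest of this subsection $V$ is simple and $L_1V_1=0$. Unitarity is not needed.

\begin{lemma}\label{le:double}
Let $h\in\frac12\ZZ_+$. The linear map
$$
V_{\le h}\otimes V_{\le h}\to V_{\le4h}
$$
which sends $a\otimes b$ to the component of $a(1)b=\sum_na_{(n)}b$ in $V_{\le4h}$ is injective.
\end{lemma}

\pf Suppose that the kernel contains $\sum_ia^i\otimes b^i\neq0$, where the $a^i$ are homogeneous and linearly independent, and all $b^i\ne0$. Let $p,q\le h$, let $v\in V_p$, and let $\psi$ be a linear function on $V_q$, extended by zero to the other weight spaces. The series
$$
E(z)=\sum_i\psi\big(v(z)a^i(1)b^i\big)
$$
is the expansion at $\infty$ of a rational function. Its only finite poles are at $0$ and $1$, and each has order at most $p+h$, because $v_{(n)}V_{\le h}=0$ for $n+1>p+h$.

The component of weight $m$ of $\sum_ia^i(1)b^i$ contributes to $E(z)$ a multiple of $z^{q-p-m}$, and only $m>4h$ occurs. Thus $E$ vanishes at $\infty$ to order greater than $3h+p\ge2(p+h)$. Hence $E=0$. Expanding $E$ at $z=1$, we get
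$$
\sum_i\psi\big((v_{(n)}a^i)(1)b^i\big)=0\qquad\text{for all }n\in\ZZ .
$$
Take for $p$ the largest weight of the $a^i$, and let $n=2p-1$. Since $\psi$ is arbitrary, we obtain $\sum B(v,a^i)b^i=0$ for all $v\in V_p$, the sum being over the $a^i$ of weight $p$. This contradicts Proposition~\ref{pr:simple}.
\epf

\begin{theorem}\label{th:growth}
Let $V$ be a simple conformal vertex algebra with $L_1V_1=0$, and let $\gamma=\gw V$. Then $\gw V_{\bar0}=\gamma$. If $\gamma<\infty$, then for all $h\ge0$ and $t>0$,
$$
d_V(h)\le\exp\big(2\pi\sqrt{\gamma h/6}\big),\qquad Z_V(t)\le\exp(\pi^2\gamma/6t).
$$
\end{theorem}

\pf The map of Lemma~\ref{le:double} preserves parity, and the even part of $V_{\le h}\otimes V_{\le h}$ has dimension at least $\frac12d_V(h)^2$. Hence $d_V(h)^2\le2d_{V_{\bar0}}(4h)$, which gives $\gw V\le\gw V_{\bar0}$. The opposite inequality is obvious.

By the same lemma, $d_V(h)^2\le d_V(4h)$. Thus for a positive $h\in\frac12\ZZ$ the number $h^{-1/2}\log d_V(h)$ does not decrease when $h$ is replaced by $4h$. It is therefore at most $2\pi\sqrt{\gamma/6}$. The bound for other $h$ follows by monotonicity.

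Finally, $V^{\otimes M}$ satisfies our hypotheses as well. Applying to it the bound just proved and (\ref{eq:gauss}), we get $Z_V(t)^M\le(1+2\sqrt{\pi M}\,\alpha)e^{M\alpha^2}$. Take the $M$-th root and let $M\to\infty$.
\epf

\subsection{Cardy's bound}

\begin{theorem}\label{th:main}
Let $V$ be a unitary conformal vertex algebra of central charge $c$. Then $\gw V\le c$, and
$$
\tr_Ve^{-tL_0}\le\exp\frac{\pi^2c}{6t},\qquad \dim V_{\le h}\le\exp\Big(2\pi\sqrt{\frac{ch}{6}}\Big)
$$
for all $t>0$ and $h\ge0$.
\end{theorem}

\pf By Proposition~\ref{pr:unit}(a) and Theorem~\ref{th:growth}, it suffices to prove that $\gw V\le c$ when $V$ is purely even. We may assume that $c>0$. By unitarity, $V$ is a direct sum of highest weight modules over the Virasoro algebra, hence
$$
Z_V(t)\le\Big(\sum_\Delta e^{-t\Delta}\dim P_\Delta\Big)\prod_{n\ge1}(1-e^{-tn})^{-1}.
$$
By Theorem~\ref{th:prim} and the estimate (\ref{eq:gauss}), the first factor contributes at most $c$ to the growth. The second contributes $1$. Thus $\gw V\le c+1$. The same inequality for $V^{\otimes M}$ reads $M\gw V\le Mc+1$, and we let $M\to\infty$.
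\epf

\begin{corollary}\label{co:free}
If a unitary vertex algebra is freely generated by $r$ even and $s$ odd fields, then $c\ge r+\frac s2$.
\end{corollary}

\noindent{\bf Remark 3.1.} (a) One has $\gw V=c$ for free bosons, free fermions and lattice vertex algebras. So the constants in Theorem~\ref{th:main} cannot be improved.

(b) The character of a holomorphic vertex algebra is modular \cite{Z}, hence is determined by $c$ and the numbers $\dim V_n$ with $n\le c/24$. Therefore only finitely many characters occur among the unitary holomorphic vertex algebras of a given central charge.

\section{Unitary Levels of the Quantum Reduction}

\subsection{The discreteness theorem}

Let $\g$ be a basic simple Lie superalgebra with a non-degenerate even invariant bilinear form $(.|.)$ and dual Coxeter number $h^\vee$. Let $e,x,f$ be an $s\ell_2$-triple in $\g_{\bar0}$, so that $[x,e]=e$, $[x,f]=-f$, $[e,f]=x$. Let $\g=\bigoplus_j\g_j$ be the eigenspace decomposition of $\ad x$, and let $\g^f$ be the centralizer of $f$. We fix a level $k\in\CC$ such that
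$$
\kappa:=k+h^\vee\ne0 .
$$
We write $W^k=W^k(\g,f)$ for the quantum reduction of the universal affine vertex algebra $V^k(\g)$, with its standard energy-momentum field, and $W_k=W_k(\g,f)$ for its simple quotient. (In \cite{KRW} the subscript is used for the universal algebra.) The level $k$ is called \emph{unitary} if $W_k$ is unitary for some conjugate linear involution $\phi$.

By \cite{KRW,KW1,DK}, the conformal vertex algebra $W^k$ is freely generated by fields $J^a$, where $a$ runs over a homogeneous basis of $\g^f$. The field $J^a$ has the parity of $a$, and it has weight $1+j$ if $a\in\g_{-j}$. The structure constants are polynomials in $k$, and $L_1$ kills the fields of weight $1$. By \cite{KRW}, Remark~2.2, the central charge is
\begin{equation}\label{eq:c}
c(k)={\rm sdim}\,\g_0-\tfrac12\,{\rm sdim}\,\g_{1/2}-\frac{12}{\kappa}(\rho-\kappa x\,|\,\rho-\kappa x),
\end{equation}
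where $\rho$ is the Weyl vector for a set of positive roots which are non-negative on $x$. Finally, $W^k$ is simple for generic $k$ (\cite{CL}, Section~3). Let
$$
D=\gw W^k=\dim\g^f_{\bar0}+\tfrac12\dim\g^f_{\bar1}.
$$

\begin{theorem}\label{th:FQS}
{\rm(a)} For each $\delta>0$ there are only finitely many unitary levels $k$ with $c(k)\le D-\delta$.

{\rm(b)} If $k$ is a unitary level and $c(k)<D$, then $W^k$ is not simple.
\end{theorem}

\pf (a) We may assume that $\delta\le D$. The function $d_{W^k}$ does not depend on $k$, and by the definition of the growth there is an $h$ such that
$$
d_{W^k}(h)>\exp\big(2\pi\sqrt{(D-\delta)h/6}\big).
$$
If $k$ is unitary and $c(k)\le D-\delta$, then Theorem~\ref{th:main} gives $d_{W_k}(h)<d_{W^k}(h)$. Hence $B$ is degenerate on $W^k_n$ for some $n\le h$. The determinant of $B$ in the monomial basis of $W^k_n$ is a polynomial in $k$. It is non-zero by generic simplicity and Proposition~\ref{pr:simple}, so it has finitely many roots.

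(b) This is a special case of Corollary~\ref{co:free}.
\epf

\subsection{The case of a Lie algebra}

From now on $\g$ is a simple Lie algebra with adjoint group $G$ and a Cartan subalgebra $\h\ni x$, and $(.|.)$ is positive definite on the real span $\h_\RR$ of the coroots. We identify $\g$ with $\g^*$. Recall that $f$ is called \emph{even} if $\ad x$ has integer eigenvalues; this is equivalent to $\g_{1/2}=0$.

\begin{theorem}\label{th:KMP}
Let $f\ne0$ be a non-principal nilpotent element of $\g$. Then $W_k(\g,f)$ has only finitely many unitary levels $k\in\CC$. For each of them $k+h^\vee$ is a positive rational number.
\end{theorem}

Principal $W$-algebras have infinitely many unitary levels by \cite{KMP3}, Theorem~1.2. So Theorem~\ref{th:KMP} proves Conjecture~8.5 of that paper. Theorem~\ref{th:FQS} will take care of positive $\kappa$, and the next three lemmas will exclude all other values.

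Let $S=f+\g^e$ be the Slodowy slice. Its symplectic leaves are the components of its intersections with the adjoint orbits, equipped with the restriction of the Kirillov--Kostant form \cite{GG}. By \cite{DK,A1}, Zhu's Poisson algebra of $W^k$ is
\begin{equation}\label{eq:R}
W^k/W^k_{(-2)}W^k\cong\CC[S]
\end{equation}
for all $k$. It is graded by conformal weight, and its bracket has degree $-1$. The class of $L$ in (\ref{eq:R}) is $\Omega/2\kappa$, where $\Omega(y)=(y|y)$. Indeed, in the formula for $L$ (\cite{KRW}, Section~2.2) every term except the Sugawara field contains a derivative.

The first lemma uses the equivariant $W$-algebra of \cite{A2}, which was applied in a similar way at irrational levels in \cite{ACK}.

\begin{lemma}\label{le:simple}
If $\kappa$ is not a positive rational number, then $W^k$ is simple.
\end{lemma}

\pf Let $\mathcal D$ be the vertex algebra of chiral differential operators on $G$ at level $k$ \cite{AG}. It contains commuting copies of $V^k(\g)$ and $V^{k'}(\g)$, where $k'+h^\vee=-\kappa$. For the second copy, $\g[t]$ acts locally finitely, $t\g[t]$ acts locally nilpotently, and the invariants of $\g[t]$ are $V^k(\g)$. Hence the Sugawara operator $L_0'$ of the second copy acts locally finitely, and its eigenvalues have the form
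$$
-\frac{(\lambda|\lambda+2\rho)}{2\kappa}+m,\qquad \lambda\text{ dominant integral},\quad m\in\ZZ_+ .
$$
By our assumption, such a number is a non-positive integer only if $\lambda=0$ and $m=0$. So the generalized kernel of $L_0'$ is killed by $t\g[t]$, and then by $\g$. Therefore it equals $V^k(\g)$, which is thus a direct summand of the $V^k(\g)$-module $\mathcal D$.

Let $\mathcal E$ be the quantum reduction of $\mathcal D$ with respect to the first copy. This vertex algebra is simple for all $k$ \cite{A2,AM}. By the above, it contains $W^k$, and there is a $W^k$-linear projection $\pi:\mathcal E\to W^k$. Let $I\neq0$ be an ideal of $W^k$. The vectors $v_{(n)}w$, where $v\in\mathcal E$ and $w\in I$, span a non-zero ideal of $\mathcal E$. By skew-symmetry and $\partial I\subset I$, it follows that $\vac$ is a linear combination of vectors $w_{(n)}v$. Applying $\pi$, we get $\vac\in I$.
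\epf

Suppose now that $f$ is even. Choose a compact conjugation $\tau$ of $\g$ with $\tau(e)=-f$ and $\tau(x)=-x$. Let $\omega$ be the automorphism of $\g$ given by the element $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ of the group $SL_2$ of our triple. It commutes with $\tau$ and agrees with $\tau$ on $e,x,f$. Since $f$ is even, $\omega^2=1$. Thus $\sigma=\omega\tau$ is a conjugate linear involution of $\g$ which fixes $e,x,f$. By the functoriality of the reduction it induces conjugate linear isomorphisms
$$
\sigma:W^k\to W^{\bar k},\qquad \sigma(L)=L,\qquad\sigma^2=1 .
$$

\begin{lemma}\label{le:real}
Let $f$ be even and non-principal. If $W^k$ has a conjugate linear automorphism $\phi$ fixing $L$, then $k\in\RR$.
\end{lemma}

\pf The map $\sigma\phi:W^k\to W^{\bar k}$ is a linear isomorphism preserving $L$. By (\ref{eq:R}) it induces a Poisson automorphism $\Phi$ of $S$ with $\Omega\circ\Phi=(\kappa/\bar\kappa)\,\Omega$. It suffices to show that $\kappa/\bar\kappa>0$.

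For a regular $\lambda\in\h$ let $S_\lambda=S\cap G\lambda$. We recall the description of the periods of this leaf; see \cite{Sl,LNS}. The space $H^2(G\lambda,\CC)$ is identified with $\h$ in such a way that real classes correspond to $\h_\RR$, and the class of the Kirillov--Kostant form, divided by a universal constant, corresponds to $\lambda$. The simultaneous resolution of $S$ identifies the restriction map $H^2(G\lambda)\to H^2(S_\lambda)$ with the restriction from the flag variety to the Springer fibre of $f$. The latter map commutes with the Weyl group. It is non-zero, because for a non-principal $f$ the Springer fibre is a projective variety of positive dimension. Hence it is injective. We conclude that the normalized periods of $S_\lambda$ are all real if and only if $\lambda\in\h_\RR$.

The map $S\to\g/\!/G$ is surjective, and its fibres $S_\lambda$ are connected. The image of $\h_\RR$ in $\g/\!/G$ is Zariski dense, and $\Phi$ permutes the symplectic leaves. So we can choose a regular $\lambda\in\h_\RR$ such that $\Phi(S_\lambda)=S_{\lambda'}$ with $\lambda'\in\h$ regular. Since $\Phi$ preserves periods, $\lambda'\in\h_\RR$. Hence $\kappa/\bar\kappa=(\lambda'|\lambda')/(\lambda|\lambda)>0$.
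\epf

For the last lemma we recall the behaviour of $W^k$ at large $k$, for an even $f$; see \cite{KW1,DK,CL}. For $a\in\g^f\cap\g_{-j}$, let $a'\in\g_0$ be the multiple of $(\ad e)^ja$ such that $(\ad f)^ja'=a$. As $a$ runs over our basis of $\g^f$, the $a'$ form a basis of $\g_0$, and
\begin{equation}\label{eq:omega}
\omega(a')=(-1)^ja' .
\end{equation}
The Miura map is a homomorphism, compatible with $\sigma$, from $W^k$ to the affine vertex algebra of $\g_0$ whose cocycle is $k(.|.)$ plus a form independent of $k$. The generator $J^a$ can be chosen so that its image has the following two properties. It is a polynomial of degree at most $j+1$ in $k$ and the currents, derivatives being given degree $0$. Its part linear in the currents is $(-k)^j\partial^ja'$ plus terms of lower degree in $k$. (To leading order in $k$, the linear part $\sum_i\partial^iv^i$ of a BRST cocycle with $v^0=a$ satisfies $[f,v^{i+1}]=-kv^i$.)

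\begin{lemma}\label{le:neg}
Let $f$ be even and $\kappa<0$. If $W^k$ is unitary, then $f$ is principal.
\end{lemma}

\pf For $\kappa<0$ consider the Hermitian form $(-1)^nB(\sigma u,v)$ on $W^k_n$. It depends continuously on $k$, and it is non-degenerate by Lemma~\ref{le:simple} and Proposition~\ref{pr:simple}. So its signature $s_n$, the number of positive squares minus the number of negative ones, does not depend on $k$. We compute $s_n$ in two ways. Let $\Delta_1,\dots,\Delta_D$ be the weights of the generators $J^a$.

First let $k\to-\infty$. The currents of $\g_0$, divided by $|k|^{1/2}$, tend to free bosons with the form $-(.|.)$. By Example~1.1 these bosons are unitary for the involution $-\tau$. The Miura image of $|k|^{-j-1/2}J^a$ tends to the field $\partial^ja'$ of the bosons. Hence $s_n$ is the signature of $(-1)^nB(\sigma u,v)$ on the weight $n$ part of the subalgebra freely generated by the fields $\partial^ja'$. We have $\sigma=(-\tau)(-\omega)$, so by Proposition~\ref{pr:unit}(c) this signature is the trace of the automorphism induced by $-\omega$. By (\ref{eq:omega}) we get
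\begin{equation}\label{eq:sig1}
\sum_ns_nq^n=\prod_{i=1}^D\prod_{m\ge0}\big(1-(-1)^{\Delta_i}q^{\Delta_i+m}\big)^{-1}.
\end{equation}

Now let $W^k$ be unitary for an involution $\phi$. Then $A=\phi\sigma$ is a linear automorphism of $W^k$ fixing $L$, and Proposition~\ref{pr:unit}(c) gives
$$
(-1)^nB(\sigma u,v)=\langle TAu,v\rangle .
$$
Since $A$ commutes with the positive operator $T$, it is self-adjoint. Thus $A$ is diagonalizable with non-zero real eigenvalues. Replacing each eigenvalue by its sign, we obtain an involutive automorphism $\iota$ of $W^k$, whose trace on $W^k_n$ is $s_n$.

Choose homogeneous generators of the polynomial algebra (\ref{eq:R}) which are eigenvectors of $\iota$, with eigenvalues $\varepsilon_i=\pm1$, and lift them to eigenvectors in $W^k$. These lifts generate $W^k$ freely, hence
\begin{equation}\label{eq:sig2}
\sum_ns_nq^n=\prod_{i=1}^D\prod_{m\ge0}\big(1-\varepsilon_iq^{\Delta_i+m}\big)^{-1}.
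\end{equation}
Comparing (\ref{eq:sig1}) and (\ref{eq:sig2}), we find by induction on $\Delta_i$ that $\varepsilon_i=(-1)^{\Delta_i}$ for all $i$. So $\iota$ acts by $(-1)^n$ on the component of degree $n$ of $\CC[S]$.

But $\iota$ preserves the Poisson bracket, which has degree $-1$. Therefore the bracket is zero. The generic leaf of $S$ has dimension $\dim\g^f-\dim\h$, so $\dim\g^f=\dim\h$ and $f$ is principal.
\epf

\noindent{\it Proof of Theorem~\ref{th:KMP}.}
Let $k$ be a unitary level, and suppose that $\kappa$ is not a positive real number. Then $W_k=W^k$ by Lemma~\ref{le:simple}. This vertex algebra is purely even, so by Proposition~\ref{pr:unit}(b) all its weights are integers. Hence $f$ is even. Lemma~\ref{le:real} now gives $\kappa<0$, and Lemma~\ref{le:neg} gives a contradiction.

Thus $\kappa>0$. Since $D=\dim\g_0+\dim\g_{1/2}$, formula (\ref{eq:c}) gives
\begin{equation}\label{eq:gap}
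D-c(k)=\frac32\dim\g_{1/2}+\frac{12}\kappa|\rho-\kappa x|^2\ \ge\ \delta:=\frac32\dim\g_{1/2}+24\big(|\rho|\,|x|-(\rho|x)\big).
\end{equation}
If $\delta=0$, then $f$ is even and $x$ is a positive multiple of $\rho$. In this case $\g_0=\h$, so that $\dim\g^f=\dim\h$ and $f$ is principal. Hence $\delta>0$, and Theorem~\ref{th:FQS}(a) shows that the set of unitary levels is finite. By Theorem~\ref{th:FQS}(b) and Lemma~\ref{le:simple}, $\kappa$ is rational.
\epf

\noindent{\bf Remark 4.1.} If $f$ is principal and $\g$ is not simply laced, then $x=\rho^\vee$ is not proportional to $\rho$, and again $\delta>0$. So, among the $W$-algebras of simple Lie algebras with $f\neq0$, only the principal ones of type $A$, $D$, $E$ have infinitely many unitary levels with $\kappa>0$. For them such a series is constructed in \cite{ACL}.

\section{The Examples of Superconformal Algebras and Admissible Levels}

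Let $\g$ be $s\ell_2$, $spo(2|1)$ or $s\ell(2|1)$, with the normalizations of \cite{KRW}, Sections~5--7. Then $W^k$ is the Virasoro, the Neveu--Schwarz or the $N=2$ vertex algebra. The known unitary discrete series are listed in the last column below, where $m\ge2$ is an integer:
$$
\begin{array}{|c|c|c|c|}
\hline
\g & D & c(k) & \kappa\\ \hline
s\ell_2 & 1 & 1-6(\kappa-1)^2/\kappa & (m+1)/m\\ \hline
spo(2|1) & 3/2 & 3/2-3(\kappa-1)^2/\kappa & (m+2)/m\\ \hline
s\ell(2|1) & 3 & 3-6\kappa & 1/m\\ \hline
\end{array}
$$
In each case the central charges of the series increase to $D$. Thus Theorem~\ref{th:FQS} recovers the thresholds of \cite{FQS1,FQS2,BFK}, and the number $D$ in it cannot be increased.

Next, let $\g$ be a simple Lie algebra, with long roots of square length $2$. Let $k=-h^\vee+p/q$ be a principal admissible level: $p\ge h^\vee$, and $q\ge1$ is prime to $p$ and to the lacing number of $\g$. Let $U$ be the quantum reduction of the simple affine vertex algebra of level $k$. If $U\ne0$, then $\gw U=D-12|\rho|^2/pq$ by \cite{KW2,AEM}. Comparing this with the equality in (\ref{eq:gap}), we obtain from Theorem~\ref{th:main} the following explicit condition.

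\begin{corollary}
If $U$ is non-zero and unitary, then
$$
|q\rho-px|^2+\frac{pq}8\dim\g_{1/2}\ \le\ |\rho|^2 .
$$
\end{corollary}

For a principal nilpotent element of a simply laced Lie algebra this reads $|p-q|\le1$, which singles out the discrete series of \cite{GKO,ACL}.

\begin{thebibliography}{ACHMP}
\small

\bibitem[ACHMP]{ACHMP} N. Afkhami-Jeddi, K. Colville, T. Hartman, A. Maloney and E. Perlmutter, Constraints on higher spin CFT$_2$, JHEP 05 (2018) 092.

\bibitem[A1]{A1} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015), 11605--11666.

\bibitem[A2]{A2} T. Arakawa, Chiral algebras of class $\mathcal S$ and Moore--Tachikawa varieties, arXiv:1811.01577.

\bibitem[ACK]{ACK} T. Arakawa, T. Creutzig and K. Kawasetsu, On lisse non-admissible minimal and principal $W$-algebras, preprint, 2024.

\bibitem[ACL]{ACL} T. Arakawa, T. Creutzig and A. Linshaw, $W$-algebras as coset vertex algebras, Invent. Math. 218 (2019), 145--195.

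\bibitem[AEM]{AEM} T. Arakawa, J. van Ekeren and A. Moreau, Singularities of nilpotent Slodowy slices and collapsing levels of $W$-algebras, Forum Math. Sigma 12 (2024).

\bibitem[AM]{AM} T. Arakawa and A. Moreau, Arc spaces and chiral symplectic cores, Publ. RIMS 57 (2021), 795--829.

\bibitem[AG]{AG} S. Arkhipov and D. Gaitsgory, Differential operators on the loop group via chiral algebras, Int. Math. Res. Not. (2002), 165--210.

\bibitem[BFK]{BFK} W. Boucher, D. Friedan and A. Kent, Determinant formulae and unitarity for the $N=2$ superconformal algebras in two dimensions or exact results on string compactification, Phys. Lett. B 172 (1986), 316--322.

\bibitem[C]{C} J. Cardy, Operator content of two-dimensional conformally invariant theories, Nucl. Phys. B 270 (1986), 186--204.

\bibitem[CKLW]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, Mem. Amer. Math. Soc. 254 (2018), no.~1213.

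\bibitem[CTW]{CTW} S. Carpi, Y. Tanimoto and M. Weiner, Unitary representations of the $W_3$-algebra with $c\ge2$, Transform. Groups 28 (2023), 561--590.

\bibitem[CGMP]{CGMP} S. Collier, Y. Gobeil, H. Maxfield and E. Perlmutter, Quantum Regge trajectories and the Virasoro analytic bootstrap, JHEP 05 (2019) 212.

\bibitem[CMMT]{CMMT} S. Collier, A. Maloney, H. Maxfield and I. Tsiares, Universal dynamics of heavy operators in CFT$_2$, JHEP 07 (2020) 074.

\bibitem[CL]{CL} T. Creutzig and A. Linshaw, Trialities of $W$-algebras, Camb. J. Math. 10 (2022), 69--194.

\bibitem[DK]{DK} A. De Sole and V. Kac, Finite vs affine $W$-algebras, Japan. J. Math. 1 (2006), 137--261.

\bibitem[DL]{DL} C. Dong and X. Lin, Unitary vertex operator algebras, J. Algebra 397 (2014), 252--277.

\bibitem[DM]{DM} C. Dong and G. Mason, On quantum Galois theory, Duke Math. J. 86 (1997), 305--321.

\bibitem[FF]{FF} B. Feigin and E. Frenkel, Quantization of the Drinfeld--Sokolov reduction, Phys. Lett. B 246 (1990), 75--81.

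\bibitem[FH]{FH} C. Fewster and S. Hollands, Quantum energy inequalities in two-dimensional conformal field theory, Rev. Math. Phys. 17 (2005), 577--612.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to vertex operator algebras and modules, Mem. Amer. Math. Soc. 104 (1993), no.~494.

\bibitem[FQS1]{FQS1} D. Friedan, Z. Qiu and S. Shenker, Conformal invariance, unitarity, and critical exponents in two dimensions, Phys. Rev. Lett. 52 (1984), 1575--1578.

\bibitem[FQS2]{FQS2} D. Friedan, Z. Qiu and S. Shenker, Superconformal invariance in two dimensions and the tricritical Ising model, Phys. Lett. B 151 (1985), 37--43.

\bibitem[GG]{GG} W. L. Gan and V. Ginzburg, Quantization of Slodowy slices, Int. Math. Res. Not. (2002), 243--255.

\bibitem[GKO]{GKO} P. Goddard, A. Kent and D. Olive, Unitary representations of the Virasoro and super-Virasoro algebras, Comm. Math. Phys. 103 (1986), 105--119.

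\bibitem[GW]{GW} R. Goodman and N. Wallach, Projective unitary positive-energy representations of ${\rm Diff}(S^1)$, J. Funct. Anal. 63 (1985), 299--321.

\bibitem[K]{K} V. Kac, Vertex algebras for beginners, 2nd ed., Amer. Math. Soc., 1998.

\bibitem[KMP1]{KMP1} V. Kac, P. M\"oseneder Frajria and P. Papi, Invariant Hermitian forms on vertex algebras, Commun. Contemp. Math. 24 (2022).

\bibitem[KMP2]{KMP2} V. Kac, P. M\"oseneder Frajria and P. Papi, Unitarity of minimal $W$-algebras and their representations I, Comm. Math. Phys. 401 (2023), 79--145.

\bibitem[KMP3]{KMP3} V. Kac, P. M\"oseneder Frajria and P. Papi, On unitary vertex operator algebras, arXiv:2610.29878.

\bibitem[KRW]{KRW} V. Kac, S.-S. Roan and M. Wakimoto, Quantum reduction for affine superalgebras, Comm. Math. Phys. 241 (2003), 307--342.

\bibitem[KW1]{KW1} V. Kac and M. Wakimoto, Quantum reduction and representation theory of superconformal algebras, Adv. Math. 185 (2004), 400--458.

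\bibitem[KW2]{KW2} V. Kac and M. Wakimoto, On rationality of $W$-algebras, Transform. Groups 13 (2008), 671--713.

\bibitem[Ku]{Ku} Y. Kusuki, Light cone bootstrap in general 2D CFTs and entanglement from light cone singularity, JHEP 01 (2019) 025.

\bibitem[LNS]{LNS} M. Lehn, Y. Namikawa and Ch. Sorger, Slodowy slices and universal Poisson deformations, Compos. Math. 148 (2012), 121--144.

\bibitem[Li]{Li} H. Li, Symmetric invariant bilinear forms on vertex operator algebras, J. Pure Appl. Algebra 96 (1994), 279--297.

\bibitem[O]{O} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint, September 2026, github.com/openai/math.

\bibitem[Sl]{Sl} P. Slodowy, Four lectures on simple groups and singularities, Comm. Math. Inst. Rijksuniv. Utrecht 11, 1980.

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras, J. Amer. Math. Soc. 9 (1996), 237--302.

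\end{thebibliography}

\end{document}
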